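\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\pr}{\operatorname{pr}}

\title{On a geometric converse to Mazur's Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which $F$-crystals occur as the crystalline cohomology, modulo torsion, of a smooth projective variety in a given odd degree. The bounds on the Hodge slopes and the symmetry of the Newton slopes turn out to be the only restrictions. Together with the theorem of Kottwitz and Rapoport, this gives a converse to Mazur's Inequality for varieties. In even degree the same crystals occur as the anti-invariant part of the cohomology of an \'etale double cover. In particular, every $F$-crystal is a direct summand of the cohomology of a smooth projective variety.
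\end{abstract}

\maketitle

\section{Introduction}

Mazur's Inequality (\cite{mazur}, \cite{mazur2}) compares two polygons attached to the cohomology of a smooth projective variety in characteristic $p$. Its converse is known as a statement of semilinear algebra. The subject of this paper is the converse for the varieties themselves. We begin with the semilinear algebra.

Let $k$ be an algebraically closed field of characteristic $p$, let $W=W(k)$ and $L=W[1/p]$, and let $\sigma$ be the Frobenius of $L$. An isocrystal is an $L$-vector space $V$ of finite dimension $r$ with a $\sigma$-linear bijection $\Phi$. It is determined up to isomorphism by its Newton vector $\nu=(\nu_1\geq\cdots\geq\nu_r)$, the list of its slopes. By an \emph{$F$-crystal} we mean a $W$-lattice $\Lambda$ in an isocrystal such that $\Phi\Lambda\subset\Lambda$. Its Hodge vector $\mu=(\mu_1\geq\cdots\geq\mu_r)$ is defined by $\Lambda/\Phi\Lambda\cong\bigoplus_i W/p^{\mu_i}$. Mazur's Inequality says that $\mu\geq\nu$ in the dominance order.

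Kottwitz and Rapoport \cite{krapo} proved that, for every integral vector $\mu\geq\nu$, the isocrystal $V$ contains a lattice with Hodge vector $\mu$. They conjectured an analogue for reductive groups, which was established by Lucarelli \cite{cathy} for split classical groups and by Gashi \cite{gashi} for all unramified groups. The lattices in question are the points of affine Deligne--Lusztig varieties, and much is now known about these varieties, also at Iwahori level (see \cite{GHKR}, \cite{he}, \cite{he2}). None of these results says whether the lattices come from geometry.

For a smooth projective variety $X$ over $k$ we write $H^n(X)=H^n_{\mathrm{cris}}(X/W)$, and we denote by $\overline H^n(X)$ its quotient by the torsion submodule. The $F$-crystal $\Lambda=\overline H^n(X)$ is subject to two restrictions.
\begin{itemize}
\item It is \emph{of level $n$}, meaning that $p^n\Lambda\subset\Phi\Lambda\subset\Lambda$, or equivalently that $0\leq\mu_i\leq n$ for all $i$. This follows from \cite[Theorem 8.20]{BO}.
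\item It is \emph{$n$-symmetric}, meaning that $\nu_i+\nu_{r+1-i}=n$ for all $i$. This follows from Poincar\'e duality and the hard Lefschetz theorem (see \cite{KM}, \cite{suh}).
\end{itemize}
For $n=1$, Manin \cite{manin} asked whether there are further restrictions. Honda and Serre showed that there are none (see \cite{tate}): every symmetric Dieudonn\'e module belongs to an abelian variety. Our first main result gives the same answer in all odd degrees.

\begin{theorem}\label{odd}
Let $n\geq3$ be odd and let $\Lambda$ be an $F$-crystal over $k$. There exists a smooth projective variety $X$ over $k$ with $\overline H^n(X)\cong\Lambda$ if and only if $\Lambda$ is of level $n$ and $n$-symmetric. In that case $X$ can be chosen of dimension $n+1$.
\end{theorem}

Applying this to the lattices of Kottwitz and Rapoport, we obtain the converse announced in the title.

\begin{corollary}\label{converse}
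Let $n\geq3$ be odd. Let $\nu$ be the Newton vector of an isocrystal of dimension $r$, and let $\mu=(\mu_1\geq\cdots\geq\mu_r)\in\Z^r$. There exists a smooth projective variety $X$ over $k$ such that $\overline H^n(X)$ has Hodge vector $\mu$ and Newton vector $\nu$ if and only if
$$\mu\geq\nu,\qquad 0\leq\mu_i\leq n,\qquad \nu_i+\nu_{r+1-i}=n\qquad(1\leq i\leq r).$$
\end{corollary}

For instance, in every characteristic there are varieties with $b_n=2$, Hodge vector $(n,0)$ and Newton vector $(n-j,j)$, for any integer $0\leq j<n/2$. The Hodge vector need not be symmetric: the pair $\mu=(3,1,1,1)$, $\nu=(\frac32,\frac32,\frac32,\frac32)$ occurs in the third cohomology of a fourfold. Theorem \ref{odd} says considerably more than the corollary. The lattices with given $\mu$ and $\nu$ usually have moduli, and each one of them is realized.

Theorem \ref{odd} is false as it stands for even $n$, since a power of an ample class contributes the slope $n/2$. We deduce it from the following result, which holds for both parities.

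\begin{theorem}\label{main}
Let $n\geq2$, and let $\Lambda\neq0$ be an $n$-symmetric $F$-crystal of level $n$. Then there exist a smooth projective variety $X$ of dimension $n+1$, a fixed-point-free involution $\iota$ of $X$, and a decomposition
$$H^n(X)=\Lambda_-\oplus\Lambda_+,$$
stable under $\Phi$ and $\iota$, such that
\begin{itemize}
\item[(i)] $\Lambda_-\cong\Lambda$ as $F$-crystals, and $\iota$ acts on $\Lambda_-$ by $-1$;
\item[(ii)] $\iota$ acts trivially on $\Lambda_+[1/p]$;
\item[(iii)] if $n$ is odd, then $\Lambda_+$ is a torsion module.
\end{itemize}
\end{theorem}

The sum of an $F$-crystal of level $n$ and its dual (see Section \ref{reduction}) is $n$-symmetric. Thus we also get a statement without any symmetry hypothesis.

\begin{corollary}\label{summand}
Every $F$-crystal of level $n\geq2$ is a direct summand of $H^n(X)$ for some smooth projective variety $X$ of dimension $n+1$.
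\end{corollary}

We should point out two things that we do not prove. First, for even $n$ we do not determine which $F$-crystals occur as the whole of $\overline H^n(X)$. Second, the Hodge vector in our statements is that of the $F$-crystal, as in \cite{krapo} and \cite{gashi}. It is given by the numbers $\dim H^j(X,\Omega^i)$ when the crystalline cohomology is torsion-free and the Hodge--de Rham spectral sequence degenerates (see \cite[\S8]{BO}). We do not control the torsion of our varieties, and we make no claim about these numbers.

The closest earlier results known to us are the case $n=1$ and the realization of supersingular K3 crystals by K3 surfaces (see \cite{ogus}). The analogous construction problem for Hodge numbers was studied by Schreieder \cite{schreieder} over $\mathbb C$, and by van Dobben de Bruyn and Paulsen \cite{DP} in characteristic $p$. As in those papers, our varieties are built from quotients of products by finite groups, an idea that goes back to Godeaux and Serre \cite{serre}. To realize the isocrystal $\Lambda[1/p]$ we use exterior powers over number fields, in the manner of Weil classes (see \cite[\S4]{deligne}).

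The main difficulty is to reach an arbitrary lattice, and we do this in two steps. We first show that, apart from its components of slope $0$ and $n$, a lattice of level $n$ is a sum of images of $n$-fold tensor products of lattices of level $1$, which Frobenius permutes in a long cycle. We then assemble these lattices into a single Dieudonn\'e module with an action of a finite group. The group has a representation that is irreducible in characteristic zero but falls into many blocks modulo a high power of $p$. Irreducibility keeps the rank from growing, and the blocks keep the different tensor products from interacting. The basic example is the standard representation of a symmetric group of $p$-power degree, whose lattices are classical (see \cite{craig}).

The paper is organized as follows. In Section \ref{reduction} we reduce Theorem \ref{main} to a statement about finite groups acting on abelian varieties, Proposition \ref{key}. Section \ref{isocrystals} proves that statement up to isogeny, and Section \ref{lattices} proves it in full. In Section \ref{groups} we apply the results to the points of affine Deligne--Lusztig varieties for reductive groups.

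\section{Reduction to abelian varieties}\label{reduction}

From now on $n\geq2$. If $N$ is an $F$-crystal of level $n$, we make $N^*=\Hom_W(N,W)$ into an $F$-crystal by the rule
$$\langle\Phi f,\Phi x\rangle=p^n\sigma\langle f,x\rangle.$$
It is again of level $n$, its slopes are the numbers $n-\nu_i$, and $N^{**}=N$. We use the same construction in level $1$.

For an abelian variety $A$ over $k$, put $\D(A)=H^1(A)^*$ and $\V(A)=\D(A)[1/p]$. These functors are covariant, and $\V$ is defined on abelian varieties up to isogeny. We recall a standard consequence of Dieudonn\'e theory. Suppose we are given a lattice of level $1$ in $\V(A')$ and a lattice in the rational prime-to-$p$ Tate module of $A'$. Then they are the two lattices of an abelian variety $A$ equipped with a quasi-isogeny to $A'$. Moreover, a self-quasi-isogeny of $A$ that stabilizes both lattices is an automorphism.

Let $A=A_1\times\cdots\times A_n$ be a product of abelian varieties. Suppose that a group $\Gamma$ acts on $A$ by automorphisms fixing the origin, or by quasi-isogenies. We say that $\Gamma$ \emph{permutes the factors} if there is a homomorphism $\gamma\mapsto w_\gamma$ from $\Gamma$ to $S_n$ such that $\gamma$ maps $A_i$ to $A_{w_\gamma(i)}$. Then $\Gamma$ acts on the summand
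$$\V(A_1)\wedge\cdots\wedge\V(A_n)\subset\textstyle\bigwedge^n\V(A).$$
This summand is isomorphic to $\V(A_1)\otimes\cdots\otimes\V(A_n)$, and the wedge notation keeps track of the signs. The lattice $\D(A_1)\wedge\cdots\wedge\D(A_n)$ in it is dual to the K\"unneth summand $H^1(A_1)\otimes\cdots\otimes H^1(A_n)$ of $H^n(A)$. We use a subscript $\Gamma$ for coinvariants and a superscript $\Gamma$ for invariants.

Theorem \ref{main} will follow from the next result.

\begin{proposition}\label{key}
Let $N\neq0$ be an $n$-symmetric $F$-crystal of level $n$. Then there exist abelian varieties $A_1,\ldots,A_n$ and a finite group $\Gamma$ of automorphisms of their product, permuting the factors, such that
$$\bigl(\D(A_1)\wedge\cdots\wedge\D(A_n)\bigr)_\Gamma/\mathrm{torsion}\cong N$$
as $F$-crystals.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}, assuming Proposition \ref{key}]
We apply the proposition to $N=\Lambda^*$. Dualizing, we obtain
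\begin{equation}\label{invariants}
\bigl(H^1(A_1)\otimes\cdots\otimes H^1(A_n)\bigr)^\Gamma\cong\Lambda.
\end{equation}
Let $\Sigma=\{\pm1\}^n$ act on $A=\prod A_i$ by sign changes, and let $\Sigma^+$ be the subgroup of elements with an even number of minus signs. The group $\Gamma$ normalizes $\Sigma$ and $\Sigma^+$, and $\Sigma^+$ acts trivially on the tensor product in (\ref{invariants}). Replacing $\Gamma$ by $\Gamma\Sigma^+$, we may assume that $\Sigma^+\subset\Gamma$. The element $\iota=(-1,1,\ldots,1)$ acts by $-1$ on (\ref{invariants}), so it does not belong to $\Gamma$. Hence $\Gamma$ has index two in $\widetilde\Gamma=\Gamma\Sigma$.

By \cite[Proposition 15]{serre} there is a smooth complete intersection $Z$ of dimension $n+1$ in a projective space on which $\widetilde\Gamma$ acts freely, by linear transformations. For $b\leq n$, the space $H^b(Z)[1/p]$ is zero if $b$ is odd, and it is spanned by a power of the hyperplane class if $b$ is even. In particular, $\widetilde\Gamma$ acts trivially on it. Put
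$$Y=A\times Z,\qquad X'=Y/\Gamma,\qquad X''=Y/\widetilde\Gamma,$$
for the diagonal action. These are smooth projective varieties, and $X'\to X''$ is an \'etale double cover with involution $\iota$.

The order of $\Gamma$ may be divisible by $p$, so it is not automatic that an invariant class on $Y$ descends to $X'$. To see that the classes in (\ref{invariants}) do descend, we work with complexes. Let $C(Y)$ be the total complex of global sections of the Godement resolution of the de Rham--Witt complex of $Y$. It computes $H^*(Y)$ together with its Frobenius \cite{illusie}, and it is contravariant in $Y$ on the level of complexes. By \'etale descent, $H^*(X')$ is the group hypercohomology $H^*(\Gamma,C(Y))$.

Let $\epsilon_i:Y\to Y$ be the morphism that replaces the coordinate in $A_i$ by $0$. The $\epsilon_i$ are commuting idempotents, and conjugation by $\widetilde\Gamma$ permutes them. Therefore
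$$\varepsilon=(1-\epsilon_1^*)\cdots(1-\epsilon_n^*)$$
is an idempotent endomorphism of $C(Y)$ that commutes with $\widetilde\Gamma$ and with $\Phi$. We define
$$\Lambda_-=H^n(\Gamma,\varepsilon C(Y)),\qquad\Lambda_+=H^n(\Gamma,(1-\varepsilon)C(Y)).$$
Then $H^n(X')=\Lambda_-\oplus\Lambda_+$, and this decomposition is stable under $\Phi$ and $\iota$.

The cohomology of an abelian variety is torsion-free, so $H^*(Y)$ is the direct sum of the modules
\begin{equation}\label{kunneth}
H^{b_1}(A_1)\otimes\cdots\otimes H^{b_n}(A_n)\otimes H^b(Z).
\end{equation}
The idempotent $\varepsilon$ projects onto the sum of those in which every $b_i\geq1$. Thus $\varepsilon C(Y)$ has no cohomology in degrees less than $n$, and its cohomology in degree $n$ is $H^1(A_1)\otimes\cdots\otimes H^1(A_n)$. By the hypercohomology spectral sequence, $\Lambda_-$ is the left-hand side of (\ref{invariants}). This gives (i) for $X'$.

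The space $\Lambda_+[1/p]$ consists of the $\Gamma$-invariants in the sum of those modules (\ref{kunneth}), with $p$ inverted, which have total degree $n$ and in which some $b_i$ is zero. On such a summand, changing the signs of the factors $i$ and $j$ acts by $(-1)^{b_i+b_j}$. Since $\Sigma^+\subset\Gamma$, only the summands in which all the $b_i$ are even can contribute. On these $\iota$ acts trivially, which gives (ii). For these summands we also have $b\equiv n\pmod 2$. If $n$ is odd they therefore vanish, which gives (iii).

It remains to lower the dimension. We use the weak Lefschetz theorem of \cite{berthelot}: restriction to a smooth hypersurface section $S$ of sufficiently large degree is an isomorphism on $H^j$ for $j<\dim S$. Cut $X''$ successively by smooth hypersurfaces of large degree until the dimension is $n+1$, and let $X$ be the inverse image of the result in $X'$. Then $X$ is smooth, connected and stable under $\iota$, and $H^n(X)\cong H^n(X')$.
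\end{proof}

Theorem \ref{odd} follows from Theorem \ref{main} and the two restrictions recalled in the Introduction. (For $\Lambda=0$ one takes a projective space.)

\section{The case of isocrystals}\label{isocrystals}

In this section we prove Proposition \ref{key} up to isogeny, with an additional property that will be needed for lattices. If $V$ is an isocrystal with slopes in $[0,n]$, we write
$$V=V_0\oplus V_\circ\oplus V_n$$
for its decomposition into the parts whose slopes are equal to $0$, strictly between $0$ and $n$, and equal to $n$.

\begin{proposition}\label{rational}
Let $V\neq0$ be an $n$-symmetric isocrystal with slopes in $[0,n]$. Then there exist an abelian variety $B$ and a finite group $\Delta$, acting on $B^n$ by quasi-isogenies and permuting the factors, with the following property. If $U_i$ denotes the isocrystal $\V$ of the $i$-th factor, there is a morphism of isocrystals
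$$\pr:U_1\wedge\cdots\wedge U_n\longrightarrow V$$
such that
\begin{itemize}
\item[(a)] $\pr$ identifies $V$ with the $\Delta$-coinvariants;
\item[(b)] every element of $V_\circ$ is of the form $\pr(u_1\wedge\cdots\wedge u_n)$, where $u_i$ lies in the part of $U_i$ with slopes in the open interval $(0,1)$.
\end{itemize}
\end{proposition}

Let $V(\lambda)$ be the simple isocrystal of slope $\lambda$. Its dimension is the denominator of $\lambda$. Every $V$ as in the proposition is a direct sum of isocrystals of the form
\begin{equation}\label{blocks}
V(\lambda)\oplus V(n-\lambda)\quad(0\leq\lambda<n/2),\qquad\text{or}\qquad V(\lambda)\quad(\lambda=n/2).
\end{equation}
We treat these first. For a number field $K$ we write $K_L=K\otimes_\Q L$.

\begin{lemma}\label{weil}
Let $V$ be one of the isocrystals (\ref{blocks}). There exist an abelian extension $K$ of $\Q$ and an abelian variety $C$ over $k$ with $K\subset\End(C)\otimes\Q$, such that $\V(C)$ is free of rank $n$ over $K_L$, its slopes are $\lambda/n$ and $1-\lambda/n$, and
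$$\textstyle\bigwedge^n_{K_L}\V(C)\cong V.$$
\end{lemma}

\begin{proof}
The characteristic polynomial of an endomorphism of $C$ on $\V(C)$ has rational coefficients. So, for any subfield $K$ of $\End(C)\otimes\Q$, the $K_L$-module $\V(C)$ is free, of rank $2\dim C/[K:\Q]$.

Suppose first that $\lambda=a/d<n/2$, in lowest terms. By \cite[Chapter X, Theorem 5]{AT}, there is a cyclic extension $F'$ of $\Q$ of degree $nd$ that has local degree $nd$ at $p$ and is totally real. Let $F$ be its subfield of degree $d$. Choose an imaginary quadratic field $K_0$ in which $p$ splits, and put $K=K_0F$ and $K'=K_0F'$. The CM field $K'$ has two primes $\mathfrak p$ and $\overline{\mathfrak p}$ above $p$, both of local degree $nd$, and complex conjugation interchanges them. Hence $K'$ has a CM type containing exactly $a$ of the $nd$ embeddings into $\overline\Q_p$ that induce $\mathfrak p$.

An abelian variety of this CM type has potentially good reduction. Let $C$ be its reduction, viewed over $k$. By the Shimura--Taniyama formula (see \cite{tate}), the summands of $\V(C)$ belonging to the two primes are isoclinic, of slopes $a/nd=\lambda/n$ and $1-\lambda/n$. As $\dim C=nd$, the rank of $\V(C)$ over $K_L$ is $n$. The field $K$ has two primes above $p$, both of local degree $d$. The corresponding summands of $\bigwedge^n_{K_L}\V(C)$ have dimension $d$, and they are quotients of $n$-th tensor powers of isoclinic isocrystals. So they are isoclinic of slopes $\lambda$ and $n-\lambda$, and their sum is isomorphic to $V$.

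Now suppose that $\lambda=n/2$, and let $E$ be a supersingular elliptic curve. If $n$ is odd, take $C=E^n$ and let $K$ be an imaginary quadratic subfield of $\End(E)\otimes\Q$. If $n$ is even, take $C=E^{n/2}$ and $K=\Q$. The exterior power is isoclinic of slope $n/2$, of dimension $2$ or $1$ respectively, so it is $V(n/2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rational}]
Write $V=\bigoplus_\alpha V^\alpha$, with each $V^\alpha$ as in (\ref{blocks}). Let $K^\alpha$ and $C^\alpha$ be given by Lemma \ref{weil}, and identify $V^\alpha$ with the exterior power in that lemma. By the Kronecker--Weber theorem, there is an even integer $\ell$ such that all the $K^\alpha$ embed in $R=\Q(\mu_\ell)$. Here $\mu_\ell$ is the group of $\ell$-th roots of unity.

In the category of abelian varieties up to isogeny, put
$$B^\alpha=R\otimes_{K^\alpha}C^\alpha,\qquad B=\prod_\alpha B^\alpha,\qquad U^\alpha=\V(B^\alpha)=R\otimes_{K^\alpha}\V(C^\alpha).$$
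Let $\Theta=\{(\zeta_1,\ldots,\zeta_n)\in\mu_\ell^n:\zeta_1\cdots\zeta_n=1\}$. The group $\Theta\rtimes\Gal(R/K^\alpha)$ acts on $(B^\alpha)^n$, the Galois group acting diagonally. Thus
$$\Delta=\Bigl(\prod_\alpha\Theta\rtimes\Gal(R/K^\alpha)\Bigr)\rtimes S_n$$
acts on $B^n$ and permutes the factors. We compute the coinvariants in stages.

The space $U_1\wedge\cdots\wedge U_n$ is the direct sum of the spaces $U^{\alpha_1}\otimes\cdots\otimes U^{\alpha_n}$. Suppose that $\alpha_i\neq\alpha_j$ for some $i,j$. In the copy of $\Theta$ indexed by $\alpha_i$, take the element with entries $-1$ in positions $i$ and $j$ and $1$ elsewhere. It acts on this summand by $-1$, so the summand contributes nothing.

Consider next the summand in which all the $\alpha_i$ equal $\alpha$. Since $\mu_\ell$ spans $R$, its $\Theta$-coinvariants form the $n$-th tensor power of $U^\alpha$ over $R_L$. This is $R\otimes_{K^\alpha}\V(C^\alpha)^{\otimes n}$, where the last tensor power is taken over $K^\alpha_L$. The trace from $R$ to $K^\alpha$ identifies the Galois coinvariants of this space with $\V(C^\alpha)^{\otimes n}$. Finally, $S_n$ acts by signed permutations, and its coinvariants are $\bigwedge^n_{K^\alpha_L}\V(C^\alpha)=V^\alpha$. This defines $\pr$ and proves (a).

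For (b), let $v=\sum_\alpha v^\alpha\in V_\circ$. Only indices $\alpha$ with $\lambda>0$ occur in this sum, and for them the slopes of $U^\alpha$ lie in $(0,1)$. Every element of the top exterior power of a free module is decomposable, so we can write $v^\alpha=c_1^\alpha\wedge\cdots\wedge c_n^\alpha$ with $c_i^\alpha\in\V(C^\alpha)$. Choose $\theta^\alpha\in R$ of trace $1$ over $K^\alpha$. Then
$$u_1=\sum_\alpha\theta^\alpha\otimes c_1^\alpha,\qquad u_i=\sum_\alpha1\otimes c_i^\alpha\quad(i\geq2)$$
have the required property.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{lattices}

Let $N$ be as in Proposition \ref{key}. Put $V=N[1/p]$, and fix $B$, $\Delta$, $U_i$ and $\pr$ as in Proposition \ref{rational}. The extreme slopes cause no trouble, for the following well-known reason.

\begin{lemma}\label{fitting}
A lattice $M\subset V$ of level $n$ is the direct sum of its intersections $M_0$, $M_\circ$ and $M_n$ with $V_0$, $V_\circ$ and $V_n$. Two such lattices with the same $M_\circ$ are isomorphic as $F$-crystals.
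\end{lemma}

\begin{proof}
By Fitting's lemma, $M$ is the sum of a part on which $\Phi$ is bijective and a part on which it is topologically nilpotent. This splits off $M_0$. The same argument for $p^n\Phi^{-1}$ splits off $M_n$. By Lang's theorem, $M_0$ has a basis fixed by $\Phi$ and $M_n$ has a basis fixed by $p^{-n}\Phi$. So these two summands are determined up to isomorphism by their ranks.
\end{proof}

Our first step expresses $N_\circ$ through lattices of level $1$. A single tensor product of such lattices will not do, so we use a cycle of them.

\begin{lemma}\label{cycles}
There exist lattices $D_i\subset U_i$ with $\bigoplus_iD_i$ stable under $\Delta$, integers $c,m\geq1$, and lattices $D_{i,a}\subset D_i$ for $1\leq i\leq n$ and $a\in\Z/m$, such that
\begin{itemize}
\item[(1)] $p^c\pr(D_1\wedge\cdots\wedge D_n)\subset N$;
\item[(2)] $\Phi D_{i,a}\subset D_{i,a+1}$ and $p\Phi^{-1}D_{i,a+1}\subset D_{i,a}$;
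\item[(3)] $N_\circ\subset\sum_a\pr(D_{1,a}\wedge\cdots\wedge D_{n,a})\subset N$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose generators $y_1,\ldots,y_r$ of the $W$-module $N_\circ$, with $r\geq1$. Using Proposition \ref{rational}(b), write
$$y_s=\pr(u_{s,1}\wedge\cdots\wedge u_{s,n}),$$
where $u_{s,i}$ lies in the part of $U_i$ with slopes in $(0,1)$. Choose lattices $D_i\subset U_i$ of level $1$ that contain all the $u_{s,i}$ and whose direct sum is stable under $\Delta$. This is possible because a finite sum of lattices of level $1$ is of level $1$. Then choose $c\geq1$ so that (1) holds.

For $b\geq0$ put $\Phi^{[b]}=\Phi^b$. For $b<0$ put $\Phi^{[b]}=(p\Phi^{-1})^{-b}$ on $U_i$ and $\Phi^{[b]}=(p^n\Phi^{-1})^{-b}$ on $V$. These operators preserve $D_i$ and $N$, and
\begin{equation}\label{diagonal}
\pr(\Phi^{[b]}u_{s,1}\wedge\cdots\wedge\Phi^{[b]}u_{s,n})=\Phi^{[b]}y_s\in N.
\end{equation}
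Both $\Phi$ and $p\Phi^{-1}$ are topologically nilpotent on an isocrystal with slopes in $(0,1)$. Hence there is $b_0\geq1$ such that $\Phi^{[b]}u_{s,i}\in p^cD_i$ for all $s$ and $i$, whenever $|b|\geq b_0$. We put $m=2b_0r$ and
$$D_{i,a}=p^cD_i+\sum_{2b_0s+b\,\equiv\,a\ (\mathrm{mod}\ m)}W\,\Phi^{[b]}u_{s,i},$$
where the sum runs over $1\leq s\leq r$ and $b\in\Z$.

The operator $\Phi\,\Phi^{[b]}$ is $1$ or $p$ times $\Phi^{[b+1]}$, and $p\Phi^{-1}\Phi^{[b+1]}$ is $p$ or $1$ times $\Phi^{[b]}$. This gives (2). The first inclusion in (3) holds because $u_{s,i}\in D_{i,2b_0s}$ for all $i$.

For the second inclusion, note that a given $a$ is congruent to $2b_0s+b$ for at most one pair $(s,b)$ with $|b|<b_0$. If there is no such pair, then $D_{i,a}=p^cD_i$ for all $i$. If there is one, then $D_{i,a}=p^cD_i+W\Phi^{[b]}u_{s,i}$ for all $i$, with the same $(s,b)$. In both cases the inclusion follows from (1) and (\ref{diagonal}).
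\end{proof}

The lattices $D_{i,a}$ are stable neither under $\Phi$ nor under $\Delta$. If we simply enlarged them to stable lattices, their tensor product would contain mixed terms that do not map into $N$. The next lemma supplies coefficients that make all the mixed terms divisible by $p^c$. For a $\Q$-vector space $T$, we write $T_L=T\otimes_\Q L$ and let $\sigma$ act through $L$.

\begin{lemma}\label{separation}
Let $\Delta$ be a finite group and let $c,m\geq1$. There exist a finite group $H$ on which $\Delta$ acts, a finite-dimensional representation $T$ of $H\rtimes\Delta$ over $\Q$, and elements $e_a\in T_L$ and $e_a^*\in T_L^\vee$ for $a\in\Z/m$, such that
\begin{itemize}
\item[(1)] $T$ is absolutely irreducible under $H$;
\item[(2)] $\sigma e_a=e_{a+1}$ and $\sigma e_a^*=e_{a+1}^*$;
\item[(3)] $\langle e_a^*,e_a\rangle\in W^\times$;
\item[(4)] for $h\in H$ and $\delta\in\Delta$, the number $\langle e_b^*,h\delta e_a\rangle$ lies in $W$, and it lies in $p^cW$ unless $\delta=1$ and $a=b$.
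\end{itemize}
\end{lemma}

We prove this lemma at the end of the section. First we show how it implies the proposition.

\begin{proof}[Proof of Proposition \ref{key}]
Fix the data of Lemma \ref{cycles}, and apply Lemma \ref{separation} to $\Delta$, $c$ and $m$. We proceed in four steps.

\emph{Step 1: the group.} Let $I$ be the set of ordered pairs $(i,j)$ of distinct elements of $\{1,\ldots,n\}$. For each $(i,j)\in I$ take a copy $T_{ij}$ of $T$, and put
$$P_i=\bigotimes_{j\neq i}\bigl(T_{ij}\otimes T_{ji}^\vee\bigr).$$
Thus $T_{ij}$ occurs in $P_i$ and its dual occurs in $P_j$. The group $H^I$ acts on every $P_i$, the component indexed by $(i,j)$ acting on $T_{ij}$ and on $T_{ij}^\vee$. By Lemma \ref{separation}(1), each $P_i$ is absolutely irreducible under $H^I$.

An element $\delta\in\Delta$, with permutation $w=w_\delta$, maps $T_{ij}$ to $T_{w(i)w(j)}$ through its action on $T$, and it maps the duals by the contragredient. So it maps $P_i$ to $P_{w(i)}$. We obtain an action of $\Gamma=H^I\rtimes\Delta$ on $\bigoplus_iP_i$, where $\Delta$ acts on $H^I$ through its actions on $H$ and on $I$.

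In the category of abelian varieties up to isogeny, put $A_i'=P_i\otimes_\Q B$. Then $\Gamma$ acts on $\prod_iA_i'$ and permutes the factors, with $H^I$ acting trivially on the copies of $B$. We have
$$\V(A_i')=P_{i,L}\otimes_LU_i,\qquad\Phi(x\otimes u)=\sigma x\otimes\Phi u.$$

Let $\kappa:P_1\otimes\cdots\otimes P_n\to\Q$ be the contraction of each $T_{ij}$ with its dual. It is invariant under $\Gamma$. By Schur's lemma it identifies the $H^I$-coinvariants with $\Q$. Together with Proposition \ref{rational}(a), this shows that the morphism of isocrystals $\pi:\V(A_1')\wedge\cdots\wedge\V(A_n')\to V$ given by
$$\pi\bigl((x_1\otimes u_1)\wedge\cdots\wedge(x_n\otimes u_n)\bigr)=\kappa(x_1\otimes\cdots\otimes x_n)\,\pr(u_1\wedge\cdots\wedge u_n)$$
identifies $V$ with the $\Gamma$-coinvariants.

\emph{Step 2: the lattice.} For $1\leq i\leq n$ and $a\in\Z/m$, put
$$x_{i,a}=\bigotimes_{j\neq i}(e_a\otimes e_a^*)\in P_{i,L}.$$
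Define
$$\widetilde D=\sum_{\gamma\in\Gamma}\ \sum_{i,a}\gamma\,(x_{i,a}\otimes D_{i,a})\subset\bigoplus_i\V(A_i').$$
This is a finitely generated $W$-module, stable under $\Gamma$, and it is the direct sum of its intersections $\widetilde D_i$ with the spaces $\V(A_i')$. Since $P_i$ is absolutely irreducible under $H^I$ and $x_{i,a}\neq0$, the module $\widetilde D_i$ is a lattice in $\V(A_i')$. We have $\sigma x_{i,a}=x_{i,a+1}$, and $\Gamma$ commutes with $\Phi$. So Lemma \ref{cycles}(2) shows that $\widetilde D_i$ is of level $1$.

Choose also lattices in the rational prime-to-$p$ Tate modules of the $A_i'$ whose direct sum is stable under $\Gamma$. As recalled in Section \ref{reduction}, we get abelian varieties $A_i$ with $\D(A_i)=\widetilde D_i$ such that $\Gamma$ acts on $\prod_iA_i$ by automorphisms. We may replace $\Gamma$ by its image in the automorphism group. By Step 1, the quotient of $(\D(A_1)\wedge\cdots\wedge\D(A_n))_\Gamma$ by its torsion is
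$$M=\pi(\widetilde D_1\wedge\cdots\wedge\widetilde D_n).$$
This is a lattice of level $n$ in $V$. We will show that $N_\circ\subset M\subset N$. Then $M_\circ=N_\circ$, and $M\cong N$ by Lemma \ref{fitting}.

\emph{Step 3: the inclusion $N_\circ\subset M$.} For $d_i\in D_{i,a}$ we have
$$\pi\bigl((x_{1,a}\otimes d_1)\wedge\cdots\wedge(x_{n,a}\otimes d_n)\bigr)=\langle e_a^*,e_a\rangle^{n(n-1)}\pr(d_1\wedge\cdots\wedge d_n).$$
The scalar is a unit by Lemma \ref{separation}(3). So the inclusion follows from Lemma \ref{cycles}(3).

\emph{Step 4: the inclusion $M\subset N$.} The module $\widetilde D_i$ is spanned by elements of the form
$$z_i=h_i\delta_i\,(x_{l_i,a_i}\otimes d_i),$$
where $h_i\in H^I$, $\delta_i\in\Delta$, $l_i=w_{\delta_i}^{-1}(i)$, $a_i\in\Z/m$ and $d_i\in D_{l_i,a_i}$. Choose one such element for each $i$. Write $h_i^{(j,j')}\in H$ for the components of $h_i$. Then
$$\pi(z_1\wedge\cdots\wedge z_n)=\Bigl(\prod_{(i,j)\in I}t_{ij}\Bigr)\pr(\delta_1d_1\wedge\cdots\wedge\delta_nd_n),\qquad t_{ij}=\bigl\langle h_j^{(i,j)}\delta_je_{a_j}^*,\ h_i^{(i,j)}\delta_ie_{a_i}\bigr\rangle.$$
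Since $H$ is normal in $H\rtimes\Delta$, we have $t_{ij}=\langle e_{a_j}^*,h\,\delta_j^{-1}\delta_i\,e_{a_i}\rangle$ for some $h\in H$. By Lemma \ref{separation}(4), every $t_{ij}$ lies in $W$, and it lies in $p^cW$ unless $(\delta_i,a_i)=(\delta_j,a_j)$.

Suppose first that the pairs $(\delta_i,a_i)$ are not all equal. Then the product of the $t_{ij}$ is divisible by $p^c$. Also $\delta_id_i\in D_i$, because $\bigoplus_iD_i$ is stable under $\Delta$. So $\pi(z_1\wedge\cdots\wedge z_n)\in N$ by Lemma \ref{cycles}(1).

Suppose next that all these pairs are equal to $(\delta,a)$. Then $l_1,\ldots,l_n$ is a permutation of $1,\ldots,n$, so $d_1\wedge\cdots\wedge d_n$ lies in $D_{1,a}\wedge\cdots\wedge D_{n,a}$. Since $\pr$ is invariant under $\Delta$, we have
$$\pr(\delta d_1\wedge\cdots\wedge\delta d_n)=\pr(d_1\wedge\cdots\wedge d_n),$$
and this lies in $N$ by Lemma \ref{cycles}(3). In both cases $\pi(z_1\wedge\cdots\wedge z_n)\in N$, as required.
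\end{proof}

It remains to construct the group $H$.

\begin{proof}[Proof of Lemma \ref{separation}]
Put $q=p^{2c}$, so that $q\geq4$. Let $v_1,\ldots,v_q$ be the standard basis of $\Q^q$, and let $T_0$ be the subspace of vectors with coordinate sum zero. It is an absolutely irreducible representation of $S_q$, which we identify with its dual by the standard inner product. Consider the following elements of $T_0$:
$$f_0=f_0^*=p^c\Bigl(v_1-\frac1q\sum_{j=1}^qv_j\Bigr),\qquad f_1=v_1-v_2,\qquad f_1^*=v_1-v_3.$$
For $s\in S_q$, a direct computation gives
\begin{equation}\label{coefficients}
\langle f_0^*,sf_0\rangle\in\{-1,\,q-1\},\qquad\langle f_1^*,sf_1\rangle\in\Z,\qquad\langle f_0^*,sf_1\rangle,\ \langle f_1^*,sf_0\rangle\in p^c\Z.
\end{equation}
Moreover, $\langle f_1^*,f_1\rangle=1$.

Next, let $H_1$ be the group of signed permutation matrices of size $m$. It acts absolutely irreducibly on $\Q^m$ and preserves $\Z^m$. Identify $\Z_p^m$ with $W(\mathbb F_{p^m})$ as a $\Z_p$-module. The primitive idempotents of the ring $W(\mathbb F_{p^m})\otimes_{\Z_p}W$ then give a basis $(g_a)_{a\in\Z/m}$ of $W^m$ with $\sigma g_a=g_{a+1}$. Let $(g_a^*)$ be the dual basis. It satisfies $\sigma g_a^*=g_{a+1}^*$, and $\langle g_b^*,h_1g_a\rangle\in W$ for all $h_1\in H_1$.

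Now put $\Omega=H_1\times\Delta$ and
$$T=\Q^m\otimes\bigotimes_{\omega\in\Omega}T_0.$$
The group $S_q^\Omega$ acts on the copies of $T_0$. The group $\Omega$ permutes these copies by left translation, and it acts on $\Q^m$ through $H_1$. Thus $T$ is a representation of
$$S_q^\Omega\rtimes\Omega=H\rtimes\Delta,\qquad\text{where }H=S_q^\Omega\rtimes H_1.$$
The image of $S_q^\Omega$ spans $1\otimes\End(\bigotimes_\omega T_0)$. Together with $H_1$ it therefore generates $\End(T)$, which proves (1).

Let $f\in\bigotimes_\omega T_0$ be the pure tensor with entry $f_1$ in position $1\in\Omega$ and $f_0$ in all other positions. Define $f^*$ in the same way from $f_1^*$ and $f_0^*$, and put
$$e_a=g_a\otimes f,\qquad e_a^*=g_a^*\otimes f^*.$$
Then (2) is clear. We have $\langle e_a^*,e_a\rangle=(q-1)^{|\Omega|-1}$, which proves (3).

For (4), write $h\delta=s\omega$ with $s\in S_q^\Omega$ and $\omega=(h_1,\delta)\in\Omega$. Then
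$$\langle e_b^*,h\delta e_a\rangle=\langle g_b^*,h_1g_a\rangle\,\langle f^*,s\omega f\rangle.$$
The first factor lies in $W$, and the second is a product of integers of the kinds listed in (\ref{coefficients}). If $\omega\neq1$, then $\omega f$ has entry $f_0$ in position $1$, where $f^*$ has entry $f_1^*$. So the second factor is divisible by $p^c$. If $\omega=1$, then $\delta=1$, and the first factor is zero unless $a=b$. This proves (4), and completes the proof of Theorem \ref{main}.
\end{proof}

\section{The case of reductive groups}\label{groups}

We end by returning to the group-theoretic converse to Mazur's Inequality. Take $k=\overline{\mathbb F}_p$, and let $G$ be a connected reductive group over $\Z_p$. For a dominant cocharacter $\mu$ and an element $b\in G(L)$, the affine Deligne--Lusztig variety is
$$X_\mu^G(b)=\{g\in G(L)/G(W):g^{-1}b\sigma(g)\in G(W)\mu(p)G(W)\}.$$
By \cite{gashi}, it is non-empty whenever the $\sigma$-conjugacy class of $b$ lies in Kottwitz's set $B(G,\mu)$, that is, whenever the group-theoretic form of Mazur's Inequality holds.

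Let $\rho$ be a representation of $G$ on a finite free $\Z_p$-module $E$. A point $g\in X_\mu^G(b)$ gives a lattice
$$\Lambda_g=\rho(g)(E\otimes_{\Z_p}W)$$
in the isocrystal $(E\otimes_{\Z_p}L,\rho(b)\sigma)$. The Hodge vector of $\Lambda_g$ is the list of weights of $\rho\circ\mu$. No minuscule hypothesis is needed for these lattices to be geometric.

\begin{corollary}\label{adlv}
Let $n\geq2$, suppose that the weights of $\rho\circ\mu$ lie in $[0,n]$, and let $g$ be any point of $X_\mu^G(b)$.
\begin{itemize}
\item[(i)] The $F$-crystal $\Lambda_g$ is a direct summand of $H^n(X)$ for some smooth projective variety $X$ of dimension $n+1$.
\item[(ii)] Suppose that $n$ is odd, and that $E[1/p]$ carries a non-degenerate bilinear form that $G$ preserves up to a character $\chi$ with $\langle\chi,\mu\rangle=n$. Then $X$ can be chosen so that $\overline H^n(X)\cong\Lambda_g$.
\end{itemize}
\end{corollary}

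\begin{proof}
The lattice $\Lambda_g$ is of level $n$, so (i) follows from Corollary \ref{summand}. In the situation of (ii), the form satisfies $(\Phi x,\Phi y)=\chi(b)\,\sigma(x,y)$. Since $g^{-1}b\sigma(g)$ lies in $G(W)\mu(p)G(W)$, the valuation of $\chi(b)$ is $\langle\chi,\mu\rangle=n$. Hence the form pairs the part of slope $\lambda$ perfectly with the part of slope $n-\lambda$. So $\Lambda_g$ is $n$-symmetric, and Theorem \ref{odd} applies.
\end{proof}

\end{document}
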